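# Hyperbolic groups of arbitrarily small growth rate, and lacunary hyperbolic groups of intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the growth rates of non-elementary hyperbolic groups are not bounded away from 1. More precisely, every non-elementary cubulated hyperbolic group has non-elementary cubulated hyperbolic quotients of arbitrarily small growth rate and arbitrarily large injectivity radius. It follows that there is a group of intermediate growth one of whose asymptotic cones is an ℝ-tree.

## 1. Introduction

For a group $G$ with a finite generating set $S$, let
$$\omega(G,S)=\lim_n |B_S(n)|^{1/n}=\inf_n |B_S(n)|^{1/n}.$$
We also write $S$ for its image in a quotient. A group is *lacunary hyperbolic* if one of its asymptotic cones is an ℝ-tree. We answer two questions negatively.

1. Is there $c>1$ such that $\omega(G,S)\ge c$ for all non-elementary hyperbolic $G$ and all $S$? See [Os, Question 2.1] and [SS].
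2. Does every lacunary hyperbolic group that is not virtually cyclic have exponential growth? See [OOS, Section 7].

**Previous results.** Koubi [K] proved that $\inf_S\omega(G,S)>1$ for each non-elementary hyperbolic $G$, and Fujiwara and Sela [FS] proved that the infimum is attained. Bounds independent of the group are known in special classes, such as amalgams [BdH]. In the other direction, Sauer and Schesler [SS] showed in 2026 that the infimal growth rates of $\mathrm{Aut}(F_{2^n})$ tend to 1. They deduced that an *acylindrically* hyperbolic group can have non-uniform exponential growth. Their groups are not hyperbolic, and Question 1 remained open. Olshanskii, Osin and Sapir [OOS] constructed amenable lacunary hyperbolic groups, but these have exponential growth.

**New results.** Call a group *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. Let $\mathcal V$ be the class of non-elementary cubulated hyperbolic groups. It contains $F_2$.

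**Theorem A.** *Let $G\in\mathcal V$ be generated by a finite set $S$, let $G\to F$ be a finite quotient, and let $\varepsilon>0$. Then $G\to F$ factors through a quotient $G'\in\mathcal V$ of $G$ with $\omega(G',S)<1+\varepsilon$.*

**Theorem B.** *Every group in $\mathcal V$ has a residually finite, lacunary hyperbolic quotient of intermediate growth.*

Together with the common quotient theorem of [MO], Theorem A recovers the existence of an acylindrically hyperbolic group of non-uniform exponential growth.

Jarnevic [J] studies the subspace $\mathrm{Cone}_G(H)$ that a subgroup $H$ defines in an asymptotic cone of $G$. A subspace is *strongly convex* if it contains every simple path with endpoints in it. By [J, Theorem 5.12], $H$ is strongly quasiconvex (Morse) if and only if $\mathrm{Cone}_G(H)$ is strongly convex in every cone. This produces cut points, and cut points rule out laws. Theorem B shows that cut points in a cone do not rule out subexponential growth.

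We use one direction of Jarnevic's criterion in Section 5 to control overlaps of relators. The other direction shows that the amenable construction of [OOS] can be made to have cut points at all scales.

**Theorem C.** *There is a two-generated elementary amenable group, not virtually cyclic, with a strongly quasiconvex infinite cyclic subgroup. All its asymptotic cones have cut points.*

The proof of Theorem A has three parts. Section 3 constructs symmetric hyperbolic quotients of irreducible right-angled Coxeter groups. Section 4 uses them to map $G$ onto a slowly growing non-elementary subgroup of a group in $\mathcal V$. Section 5 shows that such a subgroup has a quotient in $\mathcal V$. The construction uses torsion, and does not settle Question 1 for torsion-free groups.

## 2. Results used

We use [BH] for standard facts on hyperbolic groups and CAT($\kappa$) spaces. We also need the following.

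**(F1)** A virtually cubulated hyperbolic group is cubulated [W, Lemma 7.14]. Suppose a hyperbolic group $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex $X$. By [A], some normal subgroup $N_0$ of finite index acts freely with special quotient. Let $V$ be the right-angled Artin group on the hyperplanes of $N_0\backslash X$, in which crossing hyperplanes commute. By [HW], $N_0$ is a virtual retract of $V$, and $X$ embeds $N_0$-equivariantly as a convex subcomplex of the universal cover of the Salvetti complex. Quasiconvex subgroups of $\Gamma$, including the trivial one, are separable [HW]. So are their double cosets [M2].

**(F2)** In this setting a quasiconvex subgroup acts cocompactly on a convex subcomplex, and the cubical convex hull of a geodesic lies in a uniform neighbourhood of it [H1, SW]. After subdividing $X$, every element of infinite order has a combinatorial geodesic axis [H2].

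Thus $\mathcal V$ is closed under passing to finite-index overgroups, non-elementary quasiconvex subgroups, and quotients by finite normal subgroups.

**(F3)** Let $C_1,\dots,C_s$ be quasiconvex subgroups of a hyperbolic group $H$. Let $L\le H$ be infinite, with no finite-index subgroup conjugate into any $C_i$. Then $L$ has an element of infinite order, no nontrivial power of which is conjugate into any $C_i$. For $s=1$ this is [M1, Proposition 1]. In general, apply that case to $\langle y_iC_iy_i^{-1}:i\le s\rangle\le H*F(y_1,\dots,y_s)$.

**(F4)** [FW, Section 3] Let $\langle X\mid Y_1,\dots,Y_m\rangle$ be a compact cubical presentation with $\pi_1X$ hyperbolic. Suppose that each $Y_i$ deformation retracts to a closed geodesic and that $\pi_1Y_i$ is maximal cyclic. Suppose that each hyperplane of $Y_i$ has embedded carrier and contractible complement. Finally, suppose that all hyperplane carriers and all pieces in $Y_i$ have diameter less than $1/20$ of its systole. Then $\pi_1X/\langle\!\langle\pi_1Y_i\rangle\!\rangle$ is hyperbolic, cubulated and torsion-free. Here a *piece* is an intersection of $\widetilde Y_i$ with a different lift of some $\widetilde Y_j$, or with the carrier of a hyperplane disjoint from $\widetilde Y_i$.

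**(F5)** The first Grigorchuk group $\mathfrak G$ is generated by four involutions. It acts transitively on each level of the binary tree, and every point of the orbit $\mathfrak G1^\infty$ is eventually 1. The permutational wreath product $(\mathbb Z/2)\wr_{\mathfrak G1^\infty}\mathfrak G$ has growth at most $\exp(C\ell^\alpha)$ for some $\alpha<1$ [BE].

**(F6)** [Bo, Section 3] In a compact locally CAT(1) length space, call a loop *short* if its length is less than $2\pi$. Call it *shrinkable* if it is null-homotopic through short loops. A nonconstant closed local geodesic is not shrinkable. Every short loop can be homotoped, without increasing length, to a point or to a closed local geodesic. In particular, a shrinkable loop can be contracted without increasing length. The space is CAT(1) if it has no short nonconstant closed local geodesic.

## 3. Hyperbolic quotients of right-angled Coxeter groups

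Let $I$ be a finite connected graph with at least three vertices. Put
$$W_I=\langle s_i\ (i\in I)\mid s_i^2=1,\ [s_i,s_j]=1\text{ if }i,j\text{ are not adjacent}\rangle .$$
Note that edges record *non*-commutation. For $K\subseteq I$, let $W_K=\langle s_i:i\in K\rangle$, and let $\sigma_K$ be the projectivization of $\mathbb R_{\ge0}^K$. The *cotype* of $f\in\sigma_K$ is $J(f)=\{i:f_i=0\}\subsetneq K$.

For a quotient $G$ of $W_K$, define
$$D(G)=(G\times\sigma_K)/\sim,\qquad (g,f)\sim(g',f)\iff g^{-1}g'\in\langle s_j:j\in J(f)\rangle .$$
The copies of $\sigma_K$ are called *chambers*. Their facets correspond to the edges $\{g,gs_i\}$ of the Cayley graph.

**Theorem 3.1.** *Every finite-index subgroup $W'\le W_I$ contains an $\mathrm{Aut}(I)$-invariant normal subgroup of $W_I$ whose quotient $U$ is hyperbolic and cubulated, and for which $D(U)$ has a complete CAT($-1$) metric invariant under $U\rtimes\mathrm{Aut}(I)$.*

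We build a simplex of finite groups inductively, as Januszkiewicz and Świątkowski do in [JS]. The new difficulty is that the commutation relations must be kept, so the links cannot all have large girth. The use of mod 2 covers to make walls separate follows Wise [W].

### 3.1. A family of metrics

Let $A_K$ be the adjacency matrix of the subgraph induced on $K$, and let $c_K\in(0,\infty]$ be the reciprocal of its spectral radius. By Perron–Frobenius we can fix $\eta>0$ such that
$$c_K+\eta<c_J-\eta\quad\text{whenever $K$ is connected, $|K|\ge2$ and $J\subsetneq K$.}\tag{1}$$

Take a basis $(n_i)_{i\in K}$ with Gram matrix $M=\mathrm{Id}-cA_K$. For $0<c<c_K$, this matrix is positive definite and $M^{-1}=\sum c^kA_K^k$ has nonnegative entries. The cone $\{x:\langle x,n_i\rangle\ge0\text{ for all }i\}$ cuts out a spherical simplex $\sigma_K(c)$ of diameter at most $\pi/2$. We identify it with $\sigma_K$ by $f_i=\langle x,n_i\rangle$. Every vector in this cone has nonnegative coefficients in the basis $(n_i)$.

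Suppose instead that $K$ is connected, $|K|\ge3$ and $c=c_K+\eta$. Then $M$ is Lorentzian and its proper principal submatrices are positive definite. The dual basis vectors are therefore timelike. They lie in one time cone, since each pairs positively with the timelike Perron vector. So the same inequalities define a compact hyperbolic simplex.

In either geometry, the tangent cone at a point of cotype $J$ is the product of a Euclidean space with the cone over $\sigma_J(c)$.

**Lemma 3.2.** *Let $K$ be connected, $|K|\ge3$ and $0<c_0<c_K$. Let $Y$ be a finite connected complex obtained by gluing copies of $\sigma_K$ by identity maps of faces. Suppose that the piecewise spherical complex $Y(c)$ is locally CAT(1) for every $c\in[c_0,c_K)$. Then no short nonconstant closed local geodesic of $Y(c_0)$ is null-homotopic.*

Panov [P] uses a related deformation argument with (F6) for surfaces.

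*Proof.* Write vectors in the basis $(n_i)$. Let $x\cdot y$ and $\|x\|$ denote the standard dot product and norm of coefficient vectors. Put $A=A_K$ and $B=M^{-1}$. In the coordinates $f=Mx$, the spherical metric is
$$g_c(\dot f)=\frac{B(f,f)B(\dot f,\dot f)-B(f,\dot f)^2}{B(f,f)^2}.$$
We have $dB/dc=BAB$. Hence, for a unit tangent vector $v$ at $x$, holding $f$ and $\dot f$ fixed,
$$\partial_c\log g_c=v\cdot Av-x\cdot Ax=\frac{\|v\|^2-\|x\|^2}{c}.\tag{2}$$

*Step 1: the length of a closed local geodesic has nonpositive derivative in $c$.* Fold a unit-speed closed local geodesic of $Y(c)$ onto $\sigma_K(c)$. This gives a closed path $x(t)$ with $\ddot x=-x$ away from finitely many break points.

At a break point of cotype $J$, the jump $\dot x_+-\dot x_-$ is the sum of the two outgoing directions. Their components tangent to the face cancel, because the path in $Y$ is a local geodesic. Their normal components lie in the cone over $\sigma_J(c)$, so they have nonnegative coefficients. So does $x$. Therefore
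$$\int(\|\dot x\|^2-\|x\|^2)\,dt=-\sum_{\text{breaks}}x\cdot(\dot x_+-\dot x_-)\le0 .$$
Now apply (2).

*Step 2: the metrics shrink to zero.* Let $e$ be the positive unit Perron vector and put $\mu=1-c/c_K$. As $c\uparrow c_K$, we have $B=\mu^{-1}ee^T+O(1)$. Normalize $f$ by $\sum f_i=1$, so that $e\cdot f$ is bounded away from zero. Then $x=Bf/\sqrt{B(f,f)}$ satisfies $\|x\|^2\ge\mathrm{const}/\mu$.

A unit tangent vector $v$ satisfies $v\cdot f=0$, so it makes a definite angle with $\mathbb Re$. Since $v\cdot Mv=1$, its norm $\|v\|$ stays bounded. Thus (2) is at most $-\mathrm{const}/\mu$ on some interval $[c_1,c_K)$ with $c_1\ge c_0$. On this interval the metrics decrease, and the Lipschitz constants of the identity maps $Y(c_1)\to Y(c)$ tend to zero.

*Step 3: unshrinkable loops persist.* The identity $Y(c)\to Y(c')$ is $\theta$-bi-Lipschitz, with $\theta\to1$ as $c'\to c$. By (F6), a loop of $c$-length less than $2\pi/\theta^2$ is shrinkable in both metrics or in neither.

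Let $\ell(c)$ be the infimal length of a short, unshrinkable, null-homotopic loop in $Y(c)$. Put $\ell(c)=2\pi$ if there is none. The preceding observation gives $\ell(c')\le\theta^2\ell(c)$, and symmetrically, so $\ell$ is continuous. If $\ell(c)<2\pi$, then (F6) and Arzelà–Ascoli show that it is attained by a closed local geodesic. This loop remains unshrinkable for nearby parameters. By Step 1, the upper right Dini derivative of $\ell$ is everywhere nonpositive. So $\ell$ is nonincreasing.

If the lemma fails, then $\ell(c_1)\le\ell(c_0)<2\pi$. Fix a loop realizing $\ell(c_1)$. It stays short on $[c_1,c_K)$, and hence stays unshrinkable. But it has a null-homotopy through loops of bounded $c_1$-length, and by Step 2 these loops are all short for $c$ near $c_K$. This is a contradiction. ∎

### 3.2. A parity lemma

Let a hyperbolic group $\Gamma$ act properly and cocompactly on a CAT(0) cube complex $X$. Given $N\lhd\Gamma$, call the $N$-orbit of a hyperplane its *colour*. For vertices $x,y$, let $\beta_N(x,y)$ be the formal sum, mod 2, of the colours of the hyperplanes separating them. Then $\beta_N(x,z)=\beta_N(x,y)+\beta_N(y,z)$.

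The map $n\mapsto\beta_N(x,nx)$ is a homomorphism on $N$ that does not depend on $x$. Its kernel $\widehat N$ is normal in $\Gamma$, and has finite index if $N$ does.

**Lemma 3.3.** *For every $r$ there is $r_0$ such that every finite-index subgroup of $\Gamma$ contains a finite-index $N\lhd\Gamma$ with the following property. If $\beta_N(x,y)$ is supported on colours of edges in the balls $B(x,r)$ and $B(y,r)$, then $d(x,ny)\le r_0$ for some $n\in\widehat N$.*

*Proof.* Take $N_0$ and $V$ as in (F1). Let $\Delta$ be the generating set of $V$, regard $X^{(0)}$ as a subset of $V$, and put $r_0=4r|\Delta|$.

Let $V(m)$ be the intersection of the kernels of all homomorphisms from $V$ to groups of order at most $m$. It is fully invariant and has finite index. Put $\bar V=V/V(m)$ and $N=N_0\cap V(m)$. Conjugation by an element of $\Gamma$ acts on $N_0$ as a signed permutation of $\Delta$ followed by an inner automorphism of $V$. So $N\lhd\Gamma$. Since $N_0$ is a virtual retract, $N$ lies in any prescribed finite-index subgroup once $m$ is large. We prove the property for all large $m$. We may assume that $x$ lies in a fixed finite set of $N_0$-orbit representatives.

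For $\delta\in\Delta$, let $\rho_\delta$ be the retraction killing $\delta$, and let $V_\delta$ be its image. These retractions descend to $\bar V$. Put $\phi_\delta(z)=\bar z\bar V_\delta$. For an edge $zz'$, the formal mod 2 sum $\phi_\delta(z)+\phi_\delta(z')$ depends only on the colour of the edge, and vanishes unless its label is $\delta^{\pm1}$. This defines a linear map $\partial_\delta$ on sums of colours, with
$$\partial_\delta\beta_N(x,y)=\phi_\delta(x)+\phi_\delta(y).\tag{3}$$

The sets $\phi_\delta(B(x,r))$ and $\phi_\delta(B(y,r))$ must meet. Otherwise, summing coefficients over the first set would give 0 on the left of (3) and 1 on the right. Hence $v=\bar x^{-1}\bar y$ lies in $a\bar V_\delta b$ for some $a,b$ of length at most $r$. Since $\rho_\delta$ fixes $a^{-1}vb^{-1}$, we get
$$v=a'\rho_\delta(v)b',\qquad |a'|,|b'|\le2r .$$
This holds for every $\delta$. The retractions do not increase length, and their product is trivial. Applying them successively gives $|v|\le r_0$.

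Lift $v$ to $v'\in V$ with $|v'|\le r_0$. Then $xv'\in V(m)y$. There are finitely many possibilities for $x$, $v'$ and the coset $N_0y$, and $N_0$ is separable in $V$. So for large $m$ we have $xv'=ny$ with $n\in N_0$. Necessarily $n\in N$, and $d(x,ny)\le r_0$.

Finally, $\beta_N(y,ny)=\beta_N(x,y)+\beta_N(x,ny)$ is supported on colours of edges in $B(x,r+r_0)$. By (3), every $\partial_\delta$ kills it. The $\delta$-labelled hyperplanes of this ball are distinct edges of the Bass–Serre tree with vertex set $V/V_\delta$. The retract $V_\delta$ is separable, so for large $m$ their endpoints inject into $\bar V/\bar V_\delta$. The edges of a forest have linearly independent boundaries. Thus $\beta_N(y,ny)=0$, that is, $n\in\widehat N$. ∎

### 3.3. Proof of Theorem 3.1

We may assume that $W'$ is normal and $\mathrm{Aut}(I)$-invariant. By induction on $|K|$, for $K\subsetneq I$, we construct a finite quotient $G_K$ of $W_K$ with kernel in $W'$. We also construct a $G_K$-invariant partition of its Cayley edges into *walls*. We identify a wall with the union of the corresponding facets.

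Let $C_K$ be the Euclidean cone on $D(G_K)$, with chambers and walls coned off as well. The data will be $\mathrm{Aut}(I)$-equivariant and will satisfy the following.

- **(a)** For $J\subset K$, the natural map $G_J\to G_K$ is defined and injective, and the partition for $K$ restricts to that for $J$.
- **(b)** For each wall there is a function $G_K\to\mathbb Z/2$ that changes exactly across its edges. So each point off the wall lies on one of two *sides*.
- **(c)** Two points of $C_K$ that lie in no common chamber are *strictly separated* by some wall: they lie off it and on different sides.
- **(d)** For every $c\in[c_I,c_K-\eta]$, the cone $C_K$ is CAT(0) and its walls are convex.

For $|K|=1$, take $G_K=\mathbb Z/2$, so $C_K=\mathbb R$ with wall $\{0\}$. For an edge $K$, take a dihedral group of order $4m$, with $m$ large and sufficiently divisible, and let the walls be antipodal pairs of edges. For disconnected $K$, take the direct product over the components and pull back the walls of the factors. Properties (a)–(d) pass to such products.

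Now let $K\subseteq I$ be connected with $|K|\ge3$. We treat one $K$ in each $\mathrm{Aut}(I)$-orbit, invariantly under its stabilizer $\Sigma$, and transport the result.

**Step 1: a hyperbolic group.** Let $U$ be the colimit of the groups $G_J$ with $J\subsetneq K$. It is a quotient of $W_K$ with kernel in $W'$. Give $\sigma_K$ the hyperbolic metric with $c=c_K+\eta$. The tangent cones of the local developments have the form $\mathbb R^d\times C_J$, and are CAT(0) by (1) and (d). By [BH, II.12.28], the groups $G_J$ embed in $U$ and $D=D(U)$ is CAT($-1$). The action of $U$ is proper and cocompact, so $U$ is hyperbolic.

**Step 2: convex walls.** Define the walls of $U$ by the equivalence relation on edges generated by the walls of all cosets $uG_J$ with $J\subsetneq K$.

Given a wall $Z$, form a complex $Z^*$ from the disjoint union of its facets. At a point with associated coset $uG_J$, glue two facets exactly when they belong to the same wall of that coset. By (a), these gluings are consistent, and $Z^*\to D$ is locally modelled on the inclusion of a wall in $\mathbb R^d\times C_J$. By (d), it is a local isometric embedding. Since $Z^*$ is connected and complete, it is an isometric embedding [BH, II.4.14]. So $Z$ is convex, and it meets each coset $uG_J$ in at most one wall of that coset.

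By (b), every edge loop in such a coset crosses $Z$ an even number of times. These loops give a presentation of $U$, so (b) holds for $U$.

**Step 3: cubulation.** Let $p$ be an interior point of a geodesic segment in $D$ at which the segment does not locally stay in one open cell. Its two directions at $p$ project to opposite nonzero vectors of $C_J$, where $J$ is the cotype of $p$. These vectors lie in no common chamber, so by (c) a local wall strictly separates them. The corresponding wall of $D$ is convex, so it meets the segment only at $p$. It therefore strictly separates the endpoints.

It follows that (c) holds in $D$, and that the number of walls separating two points grows at least linearly with their distance. Each wall has a cocompact, hence quasiconvex, stabilizer. Sageev's construction [S, HrW] gives a proper cocompact action of $U\rtimes\Sigma$ on a CAT(0) cube complex $X$ whose hyperplanes are the walls. Chambers of $D$ determine vertices of $X$.

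For $K=I$, this proves the theorem. For $K\ne I$, it remains to construct $G_K$.

**Step 4: the finite quotient.** Choose $r$ so that every wall meeting a chamber is dual to an edge of the $r$-ball about the corresponding vertex of $X$. Let $r_0$ be given by Lemma 3.3 for $\Gamma=U\rtimes\Sigma$, and let $R$ be sufficiently large. By (F1), we can take the subgroup $N$ of that lemma inside the image of $W'\cap W_K$ in $U$, and such that:

> $(*)$ Nontrivial elements of $N$ move every point of $D$ by more than $R$, and distinct walls of the same colour are more than $R$ apart.

Put $G_K=U/\widehat N$, so that $D(G_K)=\widehat N\backslash D$. Define its walls to be the colours. Property (a) follows from Step 2 and $(*)$. The coordinates of $\beta_N(1,u)$ give the functions required in (b).

For (c), suppose that $p,q\in D(G_K)$ are not strictly separated. Lift them to chambers $u,u'$ of $D$. Every colour in the support of $\beta_N(u,u')$ passes through $p$ or $q$. By Lemma 3.3, we can choose the lifts at a distance bounded independently of $N$ and $R$, and so less than $R$. If these lifts lay in no common chamber, some wall of $D$ would strictly separate them. By $(*)$, no other wall of that colour meets the geodesic between them. That colour would then strictly separate $p$ and $q$, a contradiction. This proves (c).

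**Step 5: property (d).** Let $Y=D(G_K)$, let $Z$ be one of its walls, and let $Y'=Y\cup_ZY$ be the double. For $c\in[c_I,c_K)$, both $Y(c)$ and $Y'(c)$ are locally CAT(1). Indeed, their tangent cones are the spaces $\mathbb R^d\times C_J$ and doubles of these along convex walls. These are CAT(0) by (1), (d) and Reshetnyak's gluing theorem.

For $c\in[c_I,c_K-\eta]$, the spherical metrics on $\sigma_K$ are uniformly bi-Lipschitz to the hyperbolic one. So we may assume that short loops have hyperbolic length less than $R$. By $(*)$, a short loop in $Y(c)$ lifts to a loop in $D$, and is null-homotopic.

A short loop in $Y'(c)$ folds to a short loop in $Y(c)$, whose lift meets at most one wall $\widetilde Z$ of colour $Z$. So the original loop lifts to $D$ or to $D\cup_{\widetilde Z}D$. Both are simply connected, so this loop is null-homotopic too.

By Lemma 3.2 and (F6), $Y(c)$ and $Y'(c)$ are CAT(1). A geodesic of $Y(c)$ of length less than $\pi$ with endpoints in $Z$ is also a geodesic of $Y'(c)$. By uniqueness it is fixed by the involution of the double, so it lies in $Z$. Passing to Euclidean cones gives (d) [BH, II.3.14]. This completes the induction. ∎

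## 4. Homomorphisms with slowly growing image

**Proposition 4.1.** *Let $G\in\mathcal V$ be generated by a finite set $S$, and let $\varepsilon>0$. There is a homomorphism from $G$ to a group in $\mathcal V$ whose image $L$ is non-elementary and has $\omega(L,S)<1+\varepsilon$.*

The growth estimate uses inverted orbits [BE] and generators placed far apart in a Schreier graph of $\mathfrak G$, as in [SS].

*Proof.* Factoring out the maximal finite normal subgroup, we may assume it is trivial. We also assume that $S=S^{-1}$ and $1\notin S$. Let $G$ act properly and cocompactly on a subdivided CAT(0) cube complex $X$. Put
$$\mathcal J=\{\text{the four generators of }\mathfrak G\}\sqcup S\sqcup\{*\}.$$

**Step 1: independent hyperplanes.** We find a torsion-free normal subgroup $N$ of finite index and, for $j\in\mathcal J$, hyperplanes $\bar Z_j$ and subcomplexes $\bar\Theta_j$ of $\bar X=N\backslash X$ such that:

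1. $\bar\Theta_j$ contains the carrier of $\bar Z_j$, and the ends of each edge dual to $\bar Z_j$ can be joined in $\bar\Theta_j$ without crossing $\bar Z_j$;
2. $b\bar\Theta_i\cap\bar\Theta_j=\emptyset$ whenever $b\in B_S(3)$ and $(b,i)\ne(1,j)$.

Take a combinatorial axis $\gamma$ and a hyperplane $Z$ crossing it. Let $\Theta$ be the union of $\gamma$ and the carrier of $Z$. The stabilizer of $Z$ is quasiconvex of infinite index, so the limit set of $\Theta$ is a proper closed subset of $\partial G$. By north–south dynamics, $\Theta$ can be translated into any neighbourhood of any boundary point.

Nontrivial elements of $G$ have nowhere dense fixed sets in $\partial G$. So we can choose boundary points $\xi_j$ with $b\xi_i\ne\xi_j$ for all $b,i,j$ as in (2). Translates $\Theta_j$ of $\Theta$ close to these points satisfy the disjointness in (2) inside $X$. Write $\gamma_j,Z_j$ for their axes and hyperplanes, and co-orient $Z_j$ along $\gamma_j$.

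Consider the elements $g$ for which one of the following holds: $gb\Theta_i$ meets $\Theta_j$ for some $b,i,j$ as in (2); some $gZ_j$ crosses $Z_j$; some $gZ_j$ crosses $\gamma_j$ negatively. They form finitely many double cosets of quasiconvex subgroups, none containing 1. By (F1), we can choose $N$ avoiding them all. Then (2) holds for the images in $\bar X$. A segment of $\gamma_j$ between consecutive crossings of $NZ_j$ joins the two sides of the carrier of $\bar Z_j$, which gives (1).

**Step 2: a homomorphism.** For a finite set $\Omega$, let $W(\Omega)$ be the right-angled Coxeter group with one generator for each two-element subset of $\Omega$, where disjoint pairs commute. Put $\Lambda(\Omega)=W(\Omega)\rtimes\mathrm{Sym}(\Omega)$. The subgroups $\Lambda(\Omega')$ and $\Lambda(\Omega\setminus\Omega')$ generate their direct product.

Let $P=G/N$ and $\Omega=P\times\{0,1\}^n$, with $n$ large. Write $\Omega_t$ for the fibre over $t\in P$. The group $P$ acts on $\Omega$ by left multiplication. Define involutions $\lambda(t,j)\in\Lambda(\Omega)$ as follows.

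- If $j$ is a generator of $\mathfrak G$, then $\lambda(t,j)$ acts as $j$ on $\Omega_t$.
- If $j=s\in S$, then $\lambda(t,j)$ transposes $(t,1^n)$ and $(ts,1^n)$.
- $\lambda(t,*)$ is the Coxeter generator of the pair $\{(t,1^{n-2}00),(t,1^{n-2}01)\}$.

For a hyperplane $h$ of $\bar X$, let $\lambda(h)$ be the product of all $\lambda(t,j)$ with $t\bar Z_j=h$. By (2), distinct indices $(t,j)$ that involve a common fibre have hyperplanes with disjoint carriers. So the factors of $\lambda(h)$ commute, $\lambda(h)^2=1$, and the elements attached to crossing hyperplanes commute.

Hence the product of these elements along an edge path in $X$ depends only on its endpoints $x,y$. Call it $\lambda(x,y)$. Fix a vertex $o$. Since $p\lambda(h)p^{-1}=\lambda(ph)$ for $p\in P$, the formula
$$f_n(g)=\lambda(o,go)\,\bar g$$
defines a homomorphism $G\to\Lambda(\Omega)$, where $\bar g$ is the image of $g$ in $P$. Each $f_n(s)$ with $s\in S$ is a word in $T=P\cup\{\lambda(t,j)\}$ whose length is bounded independently of $n$.

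**Step 3: growth.** Fix $\ell\ge2$. Take $n$ so large that the $(n-1)$st letter of $g1^\infty$ is 1 for all $g\in\mathfrak G$ of length at most $\ell$.

A word of length at most $\ell$ in $T$ can be written as $\left(\prod r_i\tau_ir_i^{-1}\right)r$. Here each $\tau_i$ is one of the transpositions or Coxeter generators in $T$, and the $r_i$ are prefixes of a word $r$ of length at most $\ell$ in $\mathfrak G\wr P$. Let $O$ be the union of the images of $P\times\{1^\infty\}$ under all prefixes of $r$. Each fibre of $O$ has the form
$$\{g_1\cdots g_i1^\infty:0\le i\le\ell'\},$$
where $\ell'\le\ell$ and the $g_i$ are generators of $\mathfrak G$.

Every subset of such a fibre is the support of an element of length at most $2\ell+1$ in the wreath product of (F5). So $|O|\le C\ell^\alpha$, and there are at most $\exp(C\ell^\alpha)$ possibilities for $O$ and the element $r$. The constant $C$ is independent of $n$ and $\ell$.

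The conjugated transpositions permute the level-$n$ truncation of $O$, whose points have $(n-1)$st letter 1. The conjugated Coxeter generators belong to a set of at most $|O|$ sibling pairs, determined by $O$, whose points have $(n-1)$st letter 0. So these generators commute with each other and with the transpositions. Given $O$, the product $\prod r_i\tau_ir_i^{-1}$ therefore takes at most $|O|!\,2^{|O|}$ values.

Thus $|B_T(\ell)|\le\exp(C'\ell^\alpha\log\ell)$ for all large $n$. Choosing $\ell$ first, we get $\omega(f_n(G),S)<1+\varepsilon$ for all large $n$.

**Step 4: the image is locally full.** For $e=\{t,ts\}$ with $s\in S$, put $\Omega_e=\Omega_t\cup\Omega_{ts}$. We claim that
$$L_e=f_n(G)\cap\big(\Lambda(\Omega_e)\times\Lambda(\Omega\setminus\Omega_e)\big)\quad\text{projects onto }\Lambda(\Omega_e).\tag{4}$$

Consider the indices $(t',j)$ for which $\lambda(t',j)$ involves $\Omega_t$ or $\Omega_{ts}$. Their first coordinates are within distance 3 of each other. By Step 1, their hyperplanes are distinct, and deleting all edges dual to them leaves $\bar X^{(1)}$ connected. So for each of these hyperplanes there is a based loop crossing it once and avoiding the others.

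If $\lambda(t',j)\in\Lambda(\Omega_e)$, the image of this loop under $f_n$ lies in $\lambda(t',j)\Lambda(\Omega\setminus\Omega_e)$. These elements $\lambda(t',j)$ generate $\Lambda(\Omega_e)$. Indeed, the two copies of $\mathfrak G$ conjugate $\lambda(t,s)$ to every transposition between the two fibres, and $\mathrm{Sym}(\Omega_e)$ is transitive on pairs. This proves (4).

**Step 5: a hyperbolic target.** Let $Q$ be the image of $f_n(G)$ in $\mathrm{Sym}(\Omega)$, and let $Q''$ be its second derived subgroup. By (4), the stabilizer of $\Omega_e$ in $Q''$ induces at least $\mathrm{Alt}(\Omega_e)$. The Cayley graph of $P$ is connected, so all pairs contained in some $\Omega_e$ lie in one $Q''$-orbit $I$.

Each $f_n(s)$ sends all but boundedly many points of $\Omega_1$ into $\Omega_s$. For large $n$ it therefore sends some pair in $I$ to a pair in $I$. Since $Q''\lhd Q$, the set $I$ is $Q$-invariant.

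Join two elements of $I$ when they intersect. This graph is connected, because the pairs in $I$ form a connected spanning graph on $\Omega$. Killing the other Coxeter generators maps $f_n(G)$ onto a subgroup $L_1\le W_I\rtimes Q$. By (4), a subgroup of $L_1\cap W_I$ maps onto a finite-index subgroup of $W(\Omega_e)$, which contains $F_2$. So there is a nontrivial $z\in(L_1\cap W_I)''$.

As $W_I$ is residually finite, we can apply Theorem 3.1 with $z\notin W'$. Let $L$ be the image of $L_1$ in the cubulated hyperbolic group $U\rtimes Q$. By Step 3, $\omega(L,S)<1+\varepsilon$.

Suppose that $L$ is elementary. Then $L''$ is finite, so it fixes a point of $D(U)$. The cotype of this point is a proper $Q''$-invariant subset of $I$, and hence is empty. The point is therefore interior to a chamber and has trivial stabilizer in $U$. But the image of $z$ is a nontrivial element of $L''\cap U$. This contradiction shows that $L$ is non-elementary. ∎

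## 5. From subgroups to quotients

The following is a cubulated version of a construction of Olshanskii [Ol].

**Proposition 5.1.** *Every non-elementary subgroup $L$ of a group in $\mathcal V$ has a quotient in $\mathcal V$.*

*Proof.* **Step 1: reductions.** For $H\in\mathcal V$, let $d(H)$ be the least dimension of a CAT(0) cube complex on which a finite-index subgroup of $H$ acts properly and cocompactly. Among homomorphisms $L\to H\in\mathcal V$ with non-elementary image, choose one minimizing $d(H)$. Replace $L$ by its image.

The pointwise stabilizer $F$ of the limit set of $L$ is finite and normalized by $L$. Its normalizer is quasiconvex. Replace $H$ by $N_H(F)/F$, and $L$ by its image. By (F2), this does not increase $d(H)$. Now no finite-index subgroup of $L$ centralizes a nontrivial element of $H$.

Let a torsion-free finite-index subgroup $H_0\lhd H$ act properly and cocompactly on a subdivided CAT(0) cube complex $X$ of dimension $d(H)$. Let $C\le H_0$ be a hyperplane stabilizer. We claim that no finite-index subgroup of $L$ is conjugate in $H$ into $C$.

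Otherwise, the set of cosets $hC$ whose limit sets contain that of $L$ is nonempty and $L$-invariant. It is finite, since all these cosets meet a fixed ball. Its stabilizer $H'$ contains $L$, and contains the intersection of the corresponding groups $hCh^{-1}$ with finite index. That intersection is quasiconvex in a conjugate of $C$. By (F2), $H'\in\mathcal V$ and $d(H')<d(H)$, a contradiction.

Apply (F3) to representatives of the hyperplane stabilizers and of the centralizers of nontrivial torsion elements. We obtain $a\in L$ of infinite order with no nontrivial power conjugate into any of them. Let $E$ be the maximal elementary subgroup of $H$ containing $a$, and let $E^+$ be its subgroup fixing both ends. Each element of $E^+$ commutes with a power of $a$, so $E^+$ is torsion-free.

**Step 2: relators.** Choose a finite-index subgroup $N\lhd H$ inside $H_0$ with $H_0/N$ noncyclic. Replace $a$ by a power lying in $N$. Choose $b\in(L\cap N)\setminus E$, and generators $x_1,\dots,x_q$ of $N$ outside $E$. For integers $k\ge3$ and $M\ge1$, put
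$$r_i=x_i\,a^{m_{i1}M}\,b\,a^{m_{i2}M}\,b\cdots b\,a^{m_{ik}M},\qquad m_{ij}=(q+i-1)k+j .$$
The numbers $m_{ij}$ are distinct and lie in $[qk,2qk]$.

Let $\alpha_i$ be the bi-infinite path through 1 in a Cayley graph of $H$ that reads $r_i$ periodically. Call the displayed powers of $a$ its *blocks*. Consecutive blocks follow distinct cosets of $E$, and distinct cosets have uniformly bounded coarse intersections. So for large $M$ the paths $\alpha_i$ are quasigeodesics, with constants independent of $k$ and $M$. The translation length of $r_i$ is at least a constant multiple of $k^2M$.

**Step 3: overlaps, computed in the cone.** Let $\tau$ be the stable length of $a$, and fix $k$ and $\rho$. We claim that for large $M$, the $\rho$-neighbourhood of $\alpha_i$ meets the $\rho$-neighbourhood of each of the following sets in diameter at most $10qk\tau M$:

- any coset $hC$ of one of the representative hyperplane stabilizers;
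- any translate $h\alpha_j$, unless $i=j$ and $h\in\langle r_i\rangle$.

Suppose not. Take an asymptotic cone along a sequence of counterexamples, with scale $M$ and base points in the overlaps. It is an ℝ-tree. By [J, Theorem 5.12], limits of cosets of $E$ and of $C$ are strongly convex. So two such limits that share two points share an arc. In that case the cosets fellow-travel for unbounded lengths, and the pigeonhole principle shows that the corresponding conjugate subgroups almost surely have infinite intersection.

By the choice of $a$, a limit of $E$-cosets therefore shares no arc with a limit of $C$-cosets. Likewise, two limits of $E$-cosets share an arc only if the cosets almost surely agree.

The limit of $\alpha_i$ is a line made of blocks of lengths $m_{ij}\tau$, each lying in a limit of $E$-cosets. This excludes the first kind of overlap.

In the second kind, the common arc contains two consecutive whole blocks in its interior. Every subarc of a block determines its coset, so the two block decompositions agree there. The lengths identify the blocks. Hence $i=j$ and, as $k\ge3$, the directions agree. After multiplication on the right by a power of $r_i$, the element $h$ almost surely preserves two distinct cosets of $E$ together with their directions. It then has finite order and lies in a conjugate of $E^+$, so it is trivial. This proves the claim.

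**Step 4: the quotient.** For each $H_0$-conjugacy class of $H$-conjugates of the $r_i$, choose a representative $r$ and a combinatorial axis of $r$ in $X$. Let $\widetilde Y_r$ be the convex hull of this axis, and put $Y_r=\langle r\rangle\backslash\widetilde Y_r$.

Under a fixed quasi-isometry between $X$ and $H$, these hulls are uniformly close to the corresponding translates of the $\alpha_i$, by (F2). By Step 3, all pieces and all hyperplane carriers in $\widetilde Y_r$ have diameter $O(kM)$. The systole of $Y_r$ is at least a constant multiple of $k^2M$. The constants do not depend on $k$ or $M$. Choosing $k$ and then $M$ large gives the diameter bounds in (F4), and the carriers embed in $Y_r$.

Each $Y_r$ is compact and deformation retracts to its closed geodesic. Every hyperplane of $\widetilde Y_r$ crosses the axis once. The complement of its image in $Y_r$ is the convex region between it and its $r$-translate, and so is contractible. Step 3 also shows that $\langle r\rangle$ is maximal cyclic.

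Let $\bar H=H/\langle\!\langle r_1,\dots,r_q\rangle\!\rangle$. By (F4), the image of $H_0$ in $\bar H$ is hyperbolic, cubulated and torsion-free. It maps onto the noncyclic group $H_0/N$, so it is non-elementary. Hence $\bar H\in\mathcal V$.

The relators express each $x_i$ in terms of $a,b\in L$. So the image of $L$ contains that of $N$. It therefore has finite index in $\bar H$ and belongs to $\mathcal V$. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem A.* Growth rates do not increase in quotients. So Propositions 4.1 and 5.1 give a quotient $G_1\in\mathcal V$ of $G$ with $\omega(G_1,S)<1+\varepsilon$. Let $G'$ be the image of $G$ in $G_1\times F$. It has finite index, so $G'\in\mathcal V$. Its balls are at most $|F|$ times as large as those of $G_1$, so it has the same growth rate. ∎

*Proof of Theorem B.* Start with $G_1\in\mathcal V$ generated by $S$, and put $F_0=1$. Suppose we have constructed $G_k\in\mathcal V$ mapping onto a finite group $F_{k-1}$. Let $\delta_k\ge1$ be a hyperbolicity constant of $(G_k,S)$. By residual finiteness, $G_k\to F_{k-1}$ factors through a finite quotient $F_k$ that is injective on the ball of radius $k^2\delta_k$. By Theorem A, $G_k\to F_k$ factors through some $G_{k+1}\in\mathcal V$ with $\omega(G_{k+1},S)<1+1/k$.

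Let $G_\infty$ be the direct limit. It maps onto every $F_k$. So it is residually finite, and $G_k\to G_\infty$ is injective on the ball of radius $k^2\delta_k$. Its asymptotic cones with scaling sequence $(k\delta_k)$ are therefore ultralimits of $(1/k)$-hyperbolic geodesic spaces, and hence are ℝ-trees.

Since $G_\infty$ is a quotient of every $G_k$, we have $\omega(G_\infty,S)=1$. If it had polynomial growth, it would be virtually nilpotent by Gromov's theorem, and hence finitely presented. It would then equal some $G_k$, which is impossible. So $G_\infty$ has intermediate growth. ∎

## 7. Proof of Theorem C

We use a version of the construction in [OOS, Section 3.5]. All groups are generated by $\{a,t\}$, and $a_i=t^iat^{-i}$. Start with $G_0=\langle a\mid a^2\rangle*\langle t\rangle$.

Suppose that $G_k$ is the HNN extension of a finite group $A_k=\langle a_0,\dots,a_k\rangle$ in which $t$ conjugates $A_{k-1}$ to $\langle a_1,\dots,a_k\rangle$. Let $D_k\ge1$ be the largest word length of an element of $A_k$. Choose $R_k$ larger than the previous radii, than $2k+3$, and than $(k+1)^2D_k$. The virtually free group $G_k$ has a finite quotient $F$ that is injective on the ball of radius $R_k$. Put $A_{k+1}=\langle a_0,\dots,a_{k+1}\rangle\le F$, and let $G_{k+1}$ be the corresponding HNN extension. We have surjections $G_k\to G_{k+1}\to F$.

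Let $G$ be the direct limit. Then $G_k\to G$ is injective on the ball of radius $R_k$. By induction and Britton's lemma, $a_{k+1}\notin A_k$. So $G$ is an extension of an infinite locally finite group by $\mathbb Z$. It is elementary amenable and not virtually cyclic. The map to $\mathbb Z$ shows that $\mathrm{Cone}_G(\langle t\rangle)$ is a geodesic line in every cone.

Fix a scaling sequence $d_n\to\infty$. Let $k=k(n)$ be least with $d_n\le R_k/(k+1)$. Then $k\to\infty$, $d_n=o(R_k)$ and $D_{k-1}=o(d_n)$. So the cone is the ultralimit of the groups $G_{k(n)}$ rescaled by $d_n$.

By Bass–Serre theory, every path in $G_k$ from $t^i$ to $t^j$ meets $t^mA_{k-1}$ whenever $i<m<j$. These cosets shrink to points in the cone. A path in the cone that avoids a point can be replaced by a finite chain of limit geodesics avoiding a ball about that point. Hence every path joining two points of the line contains the segment between them, and a simple such path equals that segment.

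Thus $\mathrm{Cone}_G(\langle t\rangle)$ is strongly convex in every cone, and each of its points is a cut point. By [J, Theorem 5.12], $\langle t\rangle$ is strongly quasiconvex. ∎

## References

- [A] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
- [BE] L. Bartholdi, A. Erschler, *Growth of permutational extensions*, Invent. Math. 189 (2012).
- [Bo] B. Bowditch, *Notes on locally CAT(1) spaces*, in Geometric Group Theory, de Gruyter, 1995.
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [BdH] M. Bucher, P. de la Harpe, *Free products with amalgamation and HNN-extensions of uniformly exponential growth*, Math. Notes 67 (2000).
- [FS] K. Fujiwara, Z. Sela, *The rates of growth in a hyperbolic group*, Invent. Math. 233 (2023).
- [FW] D. Futer, D. Wise, *Cubulating random quotients of hyperbolic cubulated groups*, arXiv:2106.04497.
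- [H1] F. Haglund, *Finite index subgroups of graph products*, Geom. Dedicata 135 (2008).
- [H2] F. Haglund, *Isometries of CAT(0) cube complexes are semi-simple*, Ann. Math. Québec 47 (2023).
- [HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).
- [HrW] G. C. Hruska, D. Wise, *Finiteness properties of cubulated groups*, Compos. Math. 150 (2014).
- [JS] T. Januszkiewicz, J. Świątkowski, *Simplicial nonpositive curvature*, Publ. Math. IHÉS 104 (2006).
- [J] A. Jarnevic, *The geometry of subgroup embeddings and asymptotic cones*, arXiv:2201.08312.
- [K] M. Koubi, *Croissance uniforme dans les groupes hyperboliques*, Ann. Inst. Fourier 48 (1998).
- [M1] A. Minasyan, *Some properties of subsets of hyperbolic groups*, arXiv:math/0404473.
- [M2] A. Minasyan, *Separable subsets of GFERF negatively curved groups*, J. Algebra 304 (2006).
- [MO] A. Minasyan, D. Osin, *Acylindrically hyperbolic groups with exotic properties*, arXiv:1804.08767.
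- [Ol] A. Olshanskii, *On residualing homomorphisms and G-subgroups of hyperbolic groups*, Internat. J. Algebra Comput. 3 (1993).
- [OOS] A. Olshanskii, D. Osin, M. Sapir, *Lacunary hyperbolic groups*, Geom. Topol. 13 (2009).
- [Os] D. Osin, *Algebraic entropy of elementary amenable groups*, Geom. Dedicata 107 (2004).
- [P] D. Panov, *Complex surfaces with CAT(0) metrics*, arXiv:1010.1448.
- [S] M. Sageev, *Codimension-1 subgroups and splittings of groups*, J. Algebra 189 (1997).
- [SW] M. Sageev, D. Wise, *Cores for quasiconvex actions*, Proc. Amer. Math. Soc. 143 (2015).
- [SS] R. Sauer, E. Schesler, *Non-uniform exponential growth and the decay of growth rates in growing dimensions*, arXiv:2605.30163.
- [W] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Studies 209, 2021.
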